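\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[noabbrev,capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\OMv}{\mathsf{OMv}}

\begin{document}

\title{On Online Matrix-Vector Multiplication over the Integers \\ and Deterministic Fully-Dynamic Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of multiplying a preprocessed matrix by vectors that arrive online ($\OMv$), and its use for approximate fully dynamic matching. Let $\gamma = 2^{-12\sqrt{\log\log n}}$, so that $n^{\gamma} = 2^{(\log n)^{1-o(1)}}$.
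\begin{itemize}
\item We give a deterministic data structure that preprocesses an $n \times n$ \emph{integer} matrix with $O(\log n)$-bit entries in $n^{2+o(1)}$ time, changes an entry in $n^{o(1)}$ time, and multiplies the matrix exactly by a query vector in $\Ot(n^{2-\gamma})$ time. All bounds are worst-case. Over the integers, or even over $\F_2$, the previous algorithms known to us save only polylogarithmic factors. The factor $2^{\Omega(\sqrt{\log n})}$ saved by Larsen and Williams [SODA 2017] is specific to the Boolean semiring, and their algorithm is randomized and amortized.
\item We give a \emph{deterministic} algorithm that maintains a $(1-\eps)$-approximate matching and a $(1+\eps)$-approximate vertex cover of a fully dynamic bipartite graph in \emph{worst-case} update time $\Ot(\eps^{-5} n^{1-\gamma/6})$. This improves on the randomized amortized bound $\eps^{-O(1)} n/2^{\Omega(\sqrt{\log n})}$ of Liu [FOCS 2024].
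\end{itemize}
The data structure is a table lookup in which each table is indexed by a short encoding of the query, and the interference between coordinates is pushed into a small set of Fourier frequencies. It does not use fast matrix multiplication. Because $\gamma \to 0$, our results do not refute the $\OMv$ conjecture.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:intro}

In fully dynamic approximate matching, a bipartite graph $G = (L \cup R, E)$ with $|L| = |R| = n$ changes by edge insertions and deletions, and an algorithm must hold a matching of size at least $(1-\eps)\mu(G)$ at all times. Here $\mu(G)$ is the size of a maximum matching. The dual problem asks for a vertex cover of size at most $(1+\eps)\mu(G)$. Recomputing after every $\eps\mu(G)$ updates gives update time $O(\eps^{-2} n)$ \cite{GP13}, and in dense graphs this simple bound has been very hard to beat.

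Liu \cite{Liu24} traced the difficulty to online matrix-vector multiplication. He proved that vertex cover admits update time $n^{1-\Omega(1)}\eps^{-O(1)}$ exactly when the $\OMv$ conjecture fails, and that matching is equivalent in the same sense to an approximate, dynamic form of $\OMv$. His reductions, applied to the $\OMv$ algorithm of Larsen and Williams \cite{LW17}, give randomized amortized update time $\eps^{-O(1)} n/2^{\Omega(\sqrt{\log n})}$ for both problems. This leaves the question of how fast a preprocessed matrix can really be multiplied by a vector.

The algorithm of \cite{LW17} relies on the Boolean semiring. It samples entries to dispose of dense submatrices, and it remembers the empty submatrices found in earlier queries. Neither step helps to count, or to compute a parity. For these tasks the best method known to us is still table lookup in the style of the Four Russians \cite{ADKF70,Wil07}, which saves a factor of $\log^2 n$.

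In this paper we show that table lookup can save a factor of $2^{(\log n)^{1-o(1)}}$, deterministically and over the integers. Throughout we write\footnote{Logarithms are base $2$, and $\Ot(\cdot)$ hides factors polylogarithmic in $n$. Every such factor is $n^{o(\gamma(n))}$.}
\[ \gamma(n) := 2^{-12\sqrt{\log\log n}}. \]

\subsection{Online matrix-vector multiplication}

We work with a version of the problem that also allows the matrix to change.

\begin{definition}[Dynamic integer $\OMv$]
\label{def:omv}
Fix a constant $C$. An algorithm preprocesses a matrix $M \in \Z^{n \times n'}$, where $n' \le n$, and then receives the following operations online. All integers in the input have absolute value at most $n^C$.
\begin{itemize}
\item $\textsc{Update}(i,j,x)$: set $M_{ij} = x$.
\item $\textsc{Query}(v)$: given $v \in \Z^{n'}$, output $Mv \in \Z^n$.
\end{itemize}
\end{definition}

\begin{theorem}
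\label{thm:omv}
There is a deterministic algorithm for dynamic integer $\OMv$ with preprocessing time and space $n' \cdot n^{1+o(1)}$, worst-case time $n^{o(1)}$ per \textsc{Update}, and worst-case time
\[ \Ot\left(n \cdot \left\lceil n'/n^{\gamma(n)} \right\rceil\right) \]
per \textsc{Query}.
\end{theorem}

For square matrices the query time is $\Ot(n^{2-\gamma(n)})$. For matrices with at most $n^{\gamma(n)}$ columns, it is within a polylogarithmic factor of the length of the output.

\begin{corollary}
\label{cor:semiring}
For $n \times n$ matrices, the bounds of \cref{thm:omv} also hold over $\Z/m\Z$ for any $m \le n^{O(1)}$, and over any fixed finite semiring. In particular, $n$ online products over $\F_2$ or over the Boolean semiring can be computed deterministically in total time $\Ot(n^{3-\gamma(n)})$.
\end{corollary}
\begin{proof}
For $\Z/m\Z$, reduce the integer product modulo $m$. Over a finite semiring, $(Mv)_i$ is determined by the counts $|\{j : M_{ij} = x, v_j = y\}|$ for the $O(1)$ pairs of elements $(x,y)$. For each pair, these counts are the integer product of a $0/1$ matrix and a $0/1$ vector.
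\end{proof}

\paragraph{Interpretation of results.} The $\OMv$ conjecture \cite{HKNS15} states that $n$ online Boolean products cannot be computed in time $n^{3-\Omega(1)}$. We do not refute it, and we do not obtain update time $n^{1-\Omega(1)}$ for matching. The exponent $\gamma(n)$ tends to zero, although more slowly than $(\log n)^{-c}$ for every $c > 0$. What \cref{thm:omv} shows is that the $o(1)$ in the conjectured bound $n^{3-o(1)}$ must be far larger than $1/\sqrt{\log n}$, and that this has nothing to do with Boolean structure, randomness, or amortization. Our constants are very large and we have not tried to optimize them.

\subsection{Dynamic matching and vertex cover}

\begin{theorem}
\label{thm:matching}
Let $0 < \eps \le 1$. There is a deterministic algorithm that, after $n^{2+o(1)}$ preprocessing time, maintains a matching $N$ and a vertex cover $C$ of an initially empty, fully dynamic bipartite graph such that $|C| \le (1+\eps)|N|$ after every update. Its worst-case update time is $\Ot(\eps^{-5} n^{1-\gamma(n)/6})$.
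\end{theorem}

Since $|N| \le \mu(G) \le |C|$, the matching is $(1-\eps)$-approximate and the cover is $(1+\eps)$-approximate. The algorithm stores the edges of $N$ and the vertices of $C$ explicitly. Being deterministic, it works against adaptive adversaries. We are not aware of an earlier deterministic algorithm, even an amortized one, that beats update time $n$ in dense graphs by more than polylogarithmic factors.

\subsection{Previous work}

\paragraph{Matrix-vector multiplication.} Williams \cite{Wil07} gave query time $O(n^2/\log^2 n)$ over any fixed finite semiring. Larsen and Williams \cite{LW17} gave randomized amortized query time $n^2/2^{\Omega(\sqrt{\log n})}$ over the Boolean semiring. In the cell-probe model, Boolean products can be computed with polynomially fewer than $n^2$ probes \cite{LW17,CKL18}. Over $\F_2$, there are strong lower bounds for data structures that store $M$ verbatim together with few extra bits \cite{CKL18}. Our data structure uses more than $n^2$ extra bits and is outside their range. Recently, Alman and Vassilevska Williams \cite{AV26} refuted the 3SUM and APSP hypotheses, along with certain hinted variants of $\OMv$. The $\OMv$ conjecture itself remains in use; see for example \cite{AASW26}.

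\paragraph{Fully dynamic matching.} Between \cite{GP13} and \cite{Liu24}, a factor of $(\log^* n)^{\Omega(1)}$ was saved using the regularity lemma \cite{ABKL23}. The \emph{size} of a $(1-\eps)$-approximate matching can be maintained in time $O_\eps(n^{1-\Omega_\eps(1)})$ \cite{BKS23}. For constant $\eps$, the randomized algorithms of \cite{BG24,AKK25} have update times governed by the density of ordered Ruzsa--Szemer\'edi graphs. That density is only known to lie between $n^{o(1)}$ and $n^{1-o(1)}$, so these bounds are incomparable to \cref{thm:matching}.

\paragraph{Related techniques.} Several of our ingredients have relatives elsewhere. Answering a query by looking up short encodings of it and then interpolating is the idea behind the polynomial evaluation data structure of Kedlaya and Umans \cite{KU11}. Choosing exponents so that wanted and unwanted products land on different monomials is the basis of polynomial codes for distributed matrix multiplication \cite{DEK20}. Asking that the looked-up values be barely longer than the answer corresponds to high download rate in homomorphic secret sharing \cite{FIKW22}. Our linear construction uses combinatorial designs \cite{NW94}, in a way that resembles bounded matching vector families \cite{DGY11} and the Ruzsa--Szemer\'edi graphs of \cite{FLN02}. Our error reduction is a multilinear form of majority restoration \cite{vN56}, close in spirit to modulus-amplifying polynomials \cite{BT94}. The passage from \cref{thm:omv} to \cref{thm:matching} follows the plan of \cite{Liu24}. It is assembled from the block search of \cite{VW10}, an auction as in \cite{ALT21}, and the rebuilding method of \cite{GP13}.

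\subsection{Preliminaries}

\paragraph{General notation.} We use the word RAM with $\Theta(\log n)$-bit words, and assume that $n$ is sufficiently large. We write $[k] = \{1,\dots,k\}$, and $1_S$ for the indicator vector of a set $S$. For $A \subseteq L$ and $B \subseteq R$, the subgraph of $G$ induced by $A \cup B$ is $G[A,B]$.

\paragraph{Fourier expansions.} Let $p$ be a prime, $q = p-1$, and $\T = \F_p \setminus \{0\}$. For a \emph{frequency} $\zeta \in \Z_q^D$ and a \emph{point} $c \in \T^D$, let $\chi_\zeta(c) = \prod_i c_i^{\zeta_i}$. Then $\chi_\zeta \chi_\xi = \chi_{\zeta+\xi}$, and every function $f : \T^D \to \F_p$ has a unique expansion
\[ f = \sum_{\zeta \in \Z_q^D} \widehat{f}(\zeta)\chi_\zeta, \qquad \text{where} \quad \widehat{f}(\zeta) = q^{-D} \sum_{c \in \T^D} f(c)\chi_{-\zeta}(c). \]
The \emph{spectrum} of $f$ is the set of $\zeta$ with $\widehat{f}(\zeta) \ne 0$. By transforming one coordinate at a time, $\widehat{f}$ can be computed from $f$ with $O(Dq \cdot q^D)$ field operations. When $D = 0$ there is one point and one frequency.

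\subsection{Overview of the matrix-vector algorithm}

\subsubsection{Lookups with short labels}
Split $M$ into blocks with $k$ columns and about $m$ rows, and suppose that $v \in \{0,1\}^k$. The Four Russians method stores the answer for each row and each $v$, which forces $k = O(\log n)$. We instead keep one table for each of the $m = q^D$ points $c \in \T^D$. The table at $c$ is indexed by a \emph{label} $h(v,c)$ that has far fewer than $k$ bits. A query reads one entry from each table, which gives a function $f : \T^D \to \F_p$. We identify the rows of the block with frequencies, and arrange that $\widehat{f}(\zeta) = (Mv)_\zeta$. The block then costs about $m$ operations instead of $mk$.

By linearity it suffices to handle one matrix entry $(\zeta, j)$. Ideally, each point $c$ would compute $v_j\chi_\zeta(c)$ from its label. This is impossible, because a short label does not determine every $v_j$. So we allow an error, as long as its spectrum lies in a set $Z_j$ that depends only on $j$. If each $Z_j$ has density at most $1/(2k)$, then half of the frequencies avoid all of them, and we use those frequencies as the rows.

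\subsubsection{Steering the error}
Here is a small example. Let $D = k$, and let the label at $c$ list the values $F_s(c) = \sum_j v_j c_j^s$ for $s \in \Z_q$. Its length does not depend on $k$. The point $c$ can compute
\[ \chi_\zeta(c) \cdot c_j^{-\zeta_j} F_{\zeta_j}(c) = v_j \chi_\zeta(c) + \sum_{j' \ne j} v_{j'} \, \chi_\zeta(c) \, c_j^{-\zeta_j} c_{j'}^{\zeta_j}. \]
The variable $c_j$ does not appear in any term of the last sum. Thus the choice $s = \zeta_j$ has steered the whole error into $Z_j = \{\xi : \xi_j = 0\}$, a set of density $1/q$.

The dimension $D = k$ is far too large. In \cref{lem:linear} we replace the coordinate $j$ by a family of coordinate sets, which overlap little for different $j$. This gives $D = O(\log k)$, error density $2^{-t}$, and labels made of $2^{O(t)}$ field elements.

\subsubsection{Majority}
This construction is linear in $v$, and it reaches error density $1/k$ only when its labels are longer than $v$. To do better we use that $v_j$ is a bit. Take $2\tau-1$ copies of the construction on disjoint sets of coordinates. After dividing by $\chi_\zeta$, each copy gives an estimate $v_j + \eta_i$. Apply the multilinear extension of the majority function to these estimates. All its derivatives of order $1, \dots, \tau-1$ vanish at $(0,\dots,0)$ and at $(1,\dots,1)$. So every surviving error term contains at least $\tau$ of the $\eta_i$, and its frequency lies in $Z_j$ in at least $\tau$ of the copies. The error density falls exponentially in $\tau$, while the label length grows only linearly (\cref{lem:majority}).

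\subsubsection{Recursion}
Starting from constant error density, we would need $\Theta(\log k)$ copies, and hence $D = \Theta(\log^2 k)$. As $q^D \le n$, this does not take $k$ beyond $2^{\sqrt{\log n}}$. The remedy is to use about $\rho$ copies, each with error density $k^{-\Theta(1/\rho)}$ and labels of $k^{1/\rho}$ bits. These labels are too long to index a table. However, each copy uses its label \emph{linearly}, so computing with the label is a smaller instance of the original task, and we can recurse (\cref{lem:compose}).

Each level of the recursion divides $\log k$ by $\rho$ and loses a constant factor in the ratio $D/\log k$. With $\ell$ levels, this ratio is $\rho \cdot 2^{O(\ell)}$, where $\rho^\ell \approx \log k$. The choice $\rho = 2^\ell$ gives $\ell \approx \sqrt{\log\log k}$, which explains the form of $\gamma(n)$.

\subsection{Overview of the matching algorithm}
We apply \cref{thm:omv} to small square blocks of the adjacency matrix. To find a maximal matching of $G[A,B]$, we test each block for an edge between free vertices and scan it only if it has one. At most $n$ blocks are scanned. An auction turns $O(\eps^{-4})$ such computations into a matching and a cover of almost equal size. We run the auction in the background, once every $\Theta(\eps\mu(G))$ updates. When $\mu(G)$ is small, we run it on a subgraph with $O(\mu(G)^2)$ edges instead.

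\section{Matrix-Vector Multiplication}
\label{sec:omv}

Until \cref{subsec:integers}, we fix a prime $p$ and write $q = p-1$ and $\beta = \lceil \log p \rceil$.

\subsection{Lookup schemes}

\begin{definition}[Lookup scheme]
\label{def:scheme}
A \emph{$(k,D,b,\delta)$-scheme} consists of
\begin{enumerate}
\item (Labels) a function $h : \{0,1\}^k \times \T^D \to \{0,1\}^b$;
\item (Error sets) for each $j \in [k]$, a set $Z_j \subseteq \Z_q^D$ with $|Z_j| \le \delta q^D$;
\item (Local rules) for each $j \in [k]$ and $\zeta \in \Z_q^D$, a function $\phi_{j,\zeta} : \T^D \times \{0,1\}^b \to \F_p$.
\end{enumerate}
We require that for all $v \in \{0,1\}^k$, $j \in [k]$ and $\zeta \in \Z_q^D$,
\begin{equation}
\label{eq:scheme}
\phi_{j,\zeta}(c, h(v,c)) = v_j \chi_\zeta(c) + e(c) \quad \text{for all } c \in \T^D,
\end{equation}
where $e = e_{v,j,\zeta}$ is a function whose spectrum is contained in $Z_j$. The scheme is \emph{linear} if every local rule has the form $\phi_{j,\zeta}(c,x) = \sum_{i \in [b]} \alpha_{j,\zeta,i}(c) \, x_i$.
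\end{definition}

The \emph{size} of the scheme is $W = k q^D 2^b$. We call a family of schemes \emph{explicit} if the error sets and the table of all values $\phi_{j,\zeta}(c,x)$ can be computed in time $W^{O(1)}$, and any one label $h(v,c)$ can be computed in time $W^{O(1)}$.

\begin{lemma}
\label{lem:ds}
Suppose there is an explicit $(k,D,b,\frac{1}{2k})$-scheme of size $W \le n$. Then there is a deterministic data structure for a matrix $M \in \F_p^{n \times n'}$ with preprocessing time $nn'W^{O(1)}$, which changes an entry of $M$ in time $O(W)$, and which computes $Mv$ for $v \in \{0,1\}^{n'}$ in time
\[ O\left(\lceil n'/k \rceil \cdot (n + W^{O(1)}) + nDq\right). \]
\end{lemma}
\begin{proof}
Let $m = q^D$ and $Y = \Z_q^D \setminus \bigcup_j Z_j$, so that $|Y| \ge m/2$. After padding with zeros, split the rows into $O(n/m)$ groups of size $|Y|$ and the columns into $\lceil n'/k \rceil$ groups of size $k$. For a row group $I$ and a column group $J$, regard the corresponding block as a matrix $M^{IJ} \in \F_p^{Y \times [k]}$. Store $M$, and for all $c \in \T^D$ and $x \in \{0,1\}^b$ store
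\[ T^{IJ}[c,x] = \sum_{\zeta \in Y} \sum_{j \in [k]} M^{IJ}_{\zeta j} \, \phi_{j,\zeta}(c,x). \]
This takes time $nn'W^{O(1)}$. Changing one entry of $M$ changes one summand in each of the $m2^b \le W$ entries of a single table.

Given a query $v$, let $v^J \in \{0,1\}^k$ be its restriction to $J$. First compute $h(v^J,c)$ for all $J$ and $c$. These labels are shared by all row groups. Then, for each $I$, compute the function
\[ f^I(c) = \sum_J T^{IJ}[c, h(v^J,c)] \]
and its Fourier expansion. By \eqref{eq:scheme},
\[ f^I = \sum_{\zeta \in Y} \Big( \sum_J (M^{IJ} v^J)_\zeta \Big) \chi_\zeta + e, \]
where the spectrum of $e$ lies in $\bigcup_j Z_j$. Hence the coefficients $\widehat{f^I}(\zeta)$ for $\zeta \in Y$ are exactly the entries of $Mv$ in the rows $I$. The labels take time $\lceil n'/k \rceil W^{O(1)}$, and each of the $O(n/m)$ row groups takes time $O(m\lceil n'/k \rceil + mDq)$.
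\end{proof}

It remains to build schemes with $k$ as large as possible subject to $W = n^{o(1)}$.

\subsection{A linear scheme}

Let $A_0 = 2^{256}$.

\begin{lemma}
\label{lem:linear}
For all integers $t, r \ge 1$ with $q \ge 64r$, there is a linear $(2^{tr}, A_0tr, 2^{7t}\beta, 2^{-t})$-scheme.
\end{lemma}
\begin{proof}
Let $k = 2^{tr}$ and $D = A_0tr$. Index the $D$ coordinates by $[t] \times [r] \times [A_0]$.

\emph{Coordinate sets.} We choose words $w_1, \dots, w_k \in [A_0]^{[t] \times [r]}$ such that any two agree in at most $tr/128$ positions. This can be done greedily, because the fraction of all words that agree with a given word in more than $tr/128$ positions is at most $2^{tr} A_0^{-tr/128} = 1/k$. For $j \in [k]$ and $i \in [t]$, let
\[ S_{j,i} = \{(i, y, w_j(i,y)) : y \in [r]\}. \]
These sets have size $r$, and $S_{j,i} \cap S_{j',i'} = \emptyset$ whenever $i \ne i'$. If $j \ne j'$ then $\sum_i |S_{j,i} \cap S_{j',i}| \le tr/128$. Therefore
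\begin{equation}
\label{eq:overlap}
|S_{j,i} \cap S_{j',i}| \le r/64 \quad \text{for at least } t/2 \text{ values of } i.
\end{equation}

\emph{Error sets.} For $\xi \in \Z_q^D$, let $d_{j,i}(\xi) \in \{0,\dots,q-1\}$ be the sum modulo $q$ of the coordinates of $\xi$ in $S_{j,i}$. Define
\[ Z_j = \{\xi : d_{j,i}(\xi) < q/32 \text{ for at least } t/2 \text{ values of } i\}. \]
For uniformly random $\xi$, the values $d_{j,1}(\xi), \dots, d_{j,t}(\xi)$ are independent and uniform. Each is below $q/32$ with probability at most $1/32 + 1/q \le 1/16$. So $Z_j$ has density at most $2^t \cdot 16^{-t/2} = 2^{-t}$.

\emph{Labels.} Let $g = \lfloor q/(64r) \rfloor \ge 1$, so that $q/128 < gr \le q/64$. For $s \in \{0,\dots,127\}^t$, define
\[ a_{j,s} = g \sum_{i \in [t]} s_i 1_{S_{j,i}} \in \Z_q^D \qquad \text{and} \qquad F_s(c) = \sum_{j \in [k]} v_j \chi_{a_{j,s}}(c). \]
The label $h(v,c)$ lists the binary expansions of the $2^{7t}$ field elements $F_s(c)$. Each $F_s(c)$ is thus a fixed linear combination of the bits of the label.

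\emph{Local rules.} Given $j$ and $\zeta$, put $y_i = d_{j,i}(\zeta)$ and $s_i = \lfloor y_i/(gr) \rfloor$. Note that $s_i < 128$. The rule $\phi_{j,\zeta}$ reads $F_s(c)$ from the label and multiplies it by $\chi_{\zeta - a_{j,s}}(c)$. This is linear in the label, and
\[ \phi_{j,\zeta}(c,h(v,c)) = v_j\chi_\zeta(c) + \sum_{j' \ne j} v_{j'} \, \chi_{\zeta - a_{j,s} + a_{j',s}}(c). \]
We must show that $\xi = \zeta - a_{j,s} + a_{j',s}$ lies in $Z_j$ for every $j' \ne j$. For each $i$,
\[ d_{j,i}(\xi) \equiv (y_i - s_i g r) + s_i g \, |S_{j,i} \cap S_{j',i}| \pmod q. \]
The first summand lies in $[0, gr) \subseteq [0, q/64)$. If $i$ satisfies \eqref{eq:overlap}, the second summand is nonnegative and at most $s_i g r/64 \le y_i/64 < q/64$. Hence $d_{j,i}(\xi) < q/32$ for at least $t/2$ values of $i$, as required.
\end{proof}

\subsection{Reducing the error by majority}

The next lemma is the step that uses $v_j \in \{0,1\}$.

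\begin{lemma}
\label{lem:majority}
Let $\tau \ge 1$ be an integer and $K = 2\tau-1$. From a $(k,D,b,\delta)$-scheme one obtains a $(k, KD, Kb, (4\delta)^\tau)$-scheme.
\end{lemma}
\begin{proof}
Let $\Psi \in \F_p[X_1,\dots,X_K]$ be the multilinear polynomial that agrees with the majority function on $\{0,1\}^K$. We claim that for $u \in \{0,1\}$ there are coefficients $\psi_{u,S} \in \F_p$ with
\begin{equation}
\label{eq:psi}
\Psi(u+\eta_1, \dots, u+\eta_K) = u + \sum_{S \subseteq [K],\, |S| \ge \tau} \psi_{u,S} \prod_{i \in S} \eta_i.
\end{equation}
Indeed, fix a set $S$ with $|S| < \tau$, and set $\eta_i = 0$ for $i \notin S$. What remains of the left side is a multilinear polynomial in $(\eta_i)_{i \in S}$. It equals $u$ on the grid $\{0, 1-2u\}^S$, because there all arguments of $\Psi$ are bits and at least $\tau$ of them equal $u$. So this polynomial is the constant $u$, which proves \eqref{eq:psi}.

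Write the new points and frequencies as $c = (c^1,\dots,c^K)$ and $\zeta = (\zeta^1,\dots,\zeta^K)$, with components in $\T^D$ and $\Z_q^D$. The new label is the concatenation of $h(v,c^1), \dots, h(v,c^K)$. The new error set $Z_j'$ consists of the frequencies that have at least $\tau$ components in $Z_j$. Its density is at most $\binom{K}{\tau}\delta^\tau \le (4\delta)^\tau$. The new rule is
\[ \phi'_{j,\zeta}\big(c, (x^1,\dots,x^K)\big) = \chi_\zeta(c) \cdot \Psi\left( \frac{\phi_{j,\zeta^1}(c^1,x^1)}{\chi_{\zeta^1}(c^1)}, \dots, \frac{\phi_{j,\zeta^K}(c^K,x^K)}{\chi_{\zeta^K}(c^K)} \right). \]
On the label of $v$, the $i$-th argument of $\Psi$ is $v_j + e_i(c^i)/\chi_{\zeta^i}(c^i)$, where $e_i$ has spectrum in $Z_j$. By \eqref{eq:psi}, the rule evaluates to
\[ v_j \chi_\zeta(c) + \sum_{|S| \ge \tau} \psi_{v_j,S} \prod_{i \in S} e_i(c^i) \prod_{i \notin S} \chi_{\zeta^i}(c^i). \]
The factors of each summand depend on disjoint sets of coordinates. So every frequency in the spectrum of the summand for $S$ has its $i$-th component in $Z_j$ for all $i \in S$, and therefore lies in $Z_j'$.
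\end{proof}

\subsection{Shortening the labels by recursion}

\begin{lemma}
\label{lem:compose}
From a linear $(k,D,b,\delta)$-scheme and a $(k',D',b',\delta')$-scheme with $k' \ge b$, one obtains a $(k, D+D', b', \delta + k'\delta')$-scheme.
\end{lemma}
\begin{proof}
Pad the labels of the first scheme with zeros so that $b = k'$. Denote the first scheme by $(h, Z, \phi)$, with coefficients $\alpha_{j,\zeta,i}$, and the second by $(h', Z', \phi')$. Define
\begin{align*}
h''(v,(c,c')) &= h'(h(v,c), c'), \\
Z''_j &= \big(Z_j \times \Z_q^{D'}\big) \cup \Big(\Z_q^D \times \bigcup_{i \in [k']} Z'_i\Big), \\
\phi''_{j,(\zeta,\zeta')}((c,c'), x) &= \sum_{i \in [k']} \alpha_{j,\zeta,i}(c) \, \phi'_{i,\zeta'}(c',x).
\end{align*}
The density of $Z''_j$ is at most $\delta + k'\delta'$. Fix $v$, $j$, $\zeta$ and $\zeta'$. For each $c$, apply \eqref{eq:scheme} for the second scheme to the vector $h(v,c) \in \{0,1\}^{k'}$. This gives
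\[ \phi'_{i,\zeta'}\big(c', h''(v,(c,c'))\big) = h(v,c)_i \, \chi_{\zeta'}(c') + e_{i,c}(c'), \]
where $e_{i,c}$ has spectrum in $Z'_i$. Multiply by $\alpha_{j,\zeta,i}(c)$, sum over $i$, and apply \eqref{eq:scheme} for the first scheme. The new rule evaluates to
\[ v_j \chi_\zeta(c)\chi_{\zeta'}(c') + e(c)\chi_{\zeta'}(c') + \sum_i \alpha_{j,\zeta,i}(c) \, e_{i,c}(c'), \]
where $e$ has spectrum in $Z_j$. The second term has spectrum in $Z_j \times \Z_q^{D'}$. For every fixed $c$, the third term has spectrum in $\bigcup_i Z_i'$ as a function of $c'$. So as a function of $(c,c')$ it has spectrum in $\Z_q^D \times \bigcup_i Z_i'$.
\end{proof}

One level of the recursion combines the last three lemmas.

\begin{lemma}
\label{lem:level}
Let $\rho \ge 1$ be an integer with $q \ge 512\rho$. Let $a \ge 48$ be a multiple of $8$ with $2^{a/8} \ge \beta$. From a $(2^a, D, b, 2^{-2a})$-scheme one obtains a $(2^{\rho a}, D', b', 2^{-2\rho a})$-scheme with
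\[ D' = (64\rho-1)(D + A_0\rho a) \qquad \text{and} \qquad b' = (64\rho-1) b. \]
\end{lemma}
\begin{proof}
Apply \cref{lem:linear} with $t = a/8$ and $r = 8\rho$. This gives a linear $(2^{\rho a}, A_0\rho a, 2^{7t}\beta, 2^{-t})$-scheme, whose labels have $2^{7t}\beta \le 2^a$ bits. Composing it with the given scheme by \cref{lem:compose} gives a $(2^{\rho a}, D + A_0\rho a, b, 2^{1-t})$-scheme, because $2^{-t} + 2^a \cdot 2^{-2a} \le 2^{1-t}$. Now apply \cref{lem:majority} with $\tau = 32\rho$. Since $t \ge 6$, the error density becomes at most
\[ 2^{-(t-3) \cdot 32\rho} \le 2^{-16t\rho} = 2^{-2\rho a}. \qedhere \]
\end{proof}

\begin{lemma}
\label{lem:final}
If $\log n \le p \le O(\log n)$, then there is an explicit $(k,D,b,\frac{1}{2k})$-scheme with $k \ge n^{\gamma(n)}$ and size $W = n^{o(1)}$.
\end{lemma}
\begin{proof}
Let $\lambda = \sqrt{\log\log n}$, so that $\log n = 2^{\lambda^2}$ and $\beta = O(\lambda^2)$. Set
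\[ \ell = \lfloor \lambda \rfloor - 5, \qquad \rho = 2^\ell, \qquad a_0 = 8\max\{6, \lceil \log\beta \rceil\}. \]
Then $q \ge 512\rho$ for large $n$, and $2^{a_0} = \lambda^{O(1)}$. Start from the trivial $(2^{a_0}, 0, 2^{a_0}, 0)$-scheme, in which the label is $v$ itself and the error sets are empty. Apply \cref{lem:level} a total of $\ell$ times. After $i$ applications we have a $(2^{a_i}, D_i, b_i, 2^{-2a_i})$-scheme with $a_i = \rho^i a_0$, where
\[ \frac{D_i}{a_i} \le 64\left(\frac{D_{i-1}}{a_{i-1}} + A_0\rho\right) \qquad \text{and} \qquad \frac{b_i}{a_i} \le 64 \cdot \frac{b_{i-1}}{a_{i-1}}. \]
Hence $D_\ell \le 2A_0\rho \cdot 64^\ell a_\ell$ and $b_\ell \le 64^\ell \, 2^{a_0} a_\ell$. We take the last scheme, so $k = 2^{a_\ell}$ with $a_\ell = 2^{\ell^2}a_0$. Its error density is at most $k^{-2} \le 1/(2k)$. As $\lambda - 6 \le \ell \le \lambda - 5$, we get
\[ \log k \ge 2^{\ell^2} \ge 2^{\lambda^2 - 12\lambda} = \gamma(n)\log n \]
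and
\[ \log W \le a_\ell + \beta D_\ell + b_\ell \le \lambda^{O(1)} 2^{\ell^2 + 7\ell} \le \lambda^{O(1)} 2^{\lambda^2 - 3\lambda} = o(\log n). \]

It remains to check that the scheme is explicit. The parameters $a_i$, $D_i$ and $b_i$ increase with $i$, so at every level the error sets and the table of rules have $W^{O(1)}$ entries. We build them level by level from the formulas above. The rules of the linear schemes are never tabulated, since \cref{lem:compose} uses only their $W^{O(1)}$ coefficients $\alpha_{j,\zeta,i}(c)$. The greedy choice in \cref{lem:linear} scans $A_0^{tr} \le q^{A_0tr} \le W$ words, and $\Psi$ has at most $2^{b_\ell}$ coefficients. Finally, a label is computed by a recursion tree of depth $\ell$ with at most $b_\ell$ leaves. Each internal node evaluates $O(\rho k)$ sums $F_s(c)$ of at most $k$ monomials, so the total time is $W^{O(1)}$.
\end{proof}

\subsection{From small primes to the integers}
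\label{subsec:integers}

\begin{proof}[Proof of \cref{thm:omv}]
Splitting $v$ by sign and by binary digit reduces a query to $O(\log n)$ queries with $v \in \{0,1\}^{n'}$. For such $v$, the entries of $Mv$ have absolute value at most $n^{C+1}$. Let $P = 2(C+2)\log n$. By the prime number theorem, the product of the primes in $(P, 2P]$ exceeds $2n^{C+1}$. So $Mv$ can be recovered in time $\Ot(n)$ from its residues modulo these $O(\log n)$ primes.

For each such prime $p$, store $M \bmod p$ in the data structure of \cref{lem:ds}, using the scheme of \cref{lem:final}. We have $W^{O(1)} = n^{o(1)}$, $Dq = O(\log^2 n)$ and $k \ge n^{\gamma(n)}$, which gives the stated bounds.
\end{proof}

The only obstacle to a polynomial saving in this proof is the ratio $\log W/\log k$, which is $2^{O(\sqrt{\log\log n})}$ in \cref{lem:final}. Explicit schemes with this ratio bounded by a constant would refute the $\OMv$ conjecture. We do not know whether they exist.

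\section{Dynamic Matching and Vertex Cover}
\label{sec:matching}

In this section we abbreviate $\gamma = \gamma(n)$.

\subsection{Maximal matchings in induced subgraphs}

\begin{lemma}
\label{lem:maximal}
There is a deterministic data structure for a dynamic bipartite graph $G$, with preprocessing time $n^{2+o(1)}$ and worst-case update time $n^{o(1)}$, that given $A \subseteq L$ and $B \subseteq R$ returns a maximal matching of $G[A,B]$ in time $\Ot(n^{2-\gamma/3})$.
\end{lemma}
\begin{proof}
Let $s = \lceil n^{1/3} \rceil$, and partition each of $L$ and $R$ into $O(n/s)$ groups of size at most $s$. For each pair of groups $I \subseteq L$ and $J \subseteq R$, store the adjacency matrix of $G[I,J]$, padded to $s \times s$, in the data structure of \cref{thm:omv}. An edge update changes one entry of one of these matrices.

To answer a query, start with the empty matching and visit the pairs $(I,J)$ in any order. Call a vertex of $A \cup B$ \emph{free} if it is not yet matched. Multiply the matrix of $(I,J)$ by the indicator vector of the free vertices of $J$. If the product is nonzero at some free vertex of $I$, scan the block in time $O(s^2)$ and greedily add edges between free vertices. After the visit, $G[I,J]$ has no edge between free vertices, and this stays true. So the final matching is maximal.

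Every scan adds an edge, so the scans take total time $O(ns^2) = O(n^{5/3})$. The products take total time $\Ot((n/s)^2 \cdot s^{2-\gamma(s)})$. This is $\Ot(n^{2-\gamma/3})$, because $\gamma(s) \ge \gamma(n)$.
\end{proof}

\subsection{From maximal matchings to a matching and a cover}

We use an auction in the style of \cite{ALT21}, and read off a vertex cover from its prices.

\begin{lemma}
\label{lem:auction}
Let $H \ge 1$ be an integer and let $G$ be a bipartite graph on vertex set $V$. Using $O(H^4)$ maximal matching computations on induced subgraphs of $G$, and $O(H^4|V|)$ further time, one can deterministically find a matching $N$ and a vertex cover $C$ with $|C| \le (1+2/H)|N|$.
\end{lemma}
\begin{proof}
Each vertex $u$ has a level $\pi(u) \in \{0,\dots,H\}$. Initially all levels are $0$ and $N$ is empty. A vertex $a \in L$ is \emph{active} if it is unmatched and $\pi(a) < H$. The algorithm runs in rounds. At the start of a round, for $0 \le i < H$, let $A_i$ be the set of active vertices of level $i$, and let $B_i$ be the set of vertices of $R$ of level $i$. Compute a maximal matching $N_i$ of each $G[A_i,B_i]$. Then, for every $i$:
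\begin{itemize}
\item For each $(a,b) \in N_i$, remove the edge of $N$ at $b$ if there is one, add $(a,b)$ to $N$, and set $\pi(b) = i+1$. We call this a \emph{bid}. The previous partner of $b$, if any, is \emph{evicted}.
\item For each $a \in A_i$ that $N_i$ does not match, set $\pi(a) = i+1$.
\end{itemize}
The following properties hold between rounds.
\begin{enumerate}
\item \label{inv:edge} $\pi(b) \ge \pi(a)$ for every edge $(a,b)$ of $G$.
\item \label{inv:match} $\pi(b) = \pi(a)+1$ for every $(a,b) \in N$.
\item \label{inv:free} Every unmatched $b \in R$ has $\pi(b) = 0$.
\end{enumerate}
The last two are immediate. For the first, suppose that $a$ rises from level $i$ to level $i+1$. By maximality, $N_i$ matches all neighbors of $a$ in $B_i$, so they rise as well.

We stop after the first round that leaves at most $|N|/H$ active vertices. We claim that this happens within $2H^3+1$ rounds. After the first round $N$ is a maximal matching of $G$, and $|N|$ never decreases, so $|N| \ge \mu(G)/2$ from then on. The total number of bids is $\sum_{b \in R} \pi(b) \le H\mu(G)$. Divide the next $2H^3$ rounds into $2H^2$ windows of $H$ consecutive rounds. Some window has at most $\mu(G)/(2H) \le |N|/H$ bids. A vertex of $L$ that stays unmatched throughout a window reaches level $H$. So every vertex that is active at the end of this window was evicted during it, and there are at most $|N|/H$ of these. This proves the claim.

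When the algorithm stops, define for $i \in [H]$
\[ C_i = \{a \in L : \pi(a) < i\} \cup \{b \in R : \pi(b) \ge i\}. \]
Each $C_i$ is a vertex cover by property~\ref{inv:edge}. By property~\ref{inv:free}, every unmatched vertex of $C_i$ is an active vertex of $L$. By property~\ref{inv:match}, an edge $(a,b) \in N$ has both endpoints in $C_i$ only when $i = \pi(b)$. Averaging over $i$, the smallest $C_i$ has size at most $|N| + |N|/H + |N|/H$.
\end{proof}

\begin{lemma}
\label{lem:rebuild}
Suppose that $G$ is stored both in adjacency lists and in the data structure of \cref{lem:maximal}, and that we are given a vertex cover $C_0$ of $G$. Then we can find a matching $N$ and a vertex cover $C$ with $|C| \le (1+\eps/4)|N|$ in time $\Ot(\eps^{-4}\min\{(|C_0|+1)^2, n^{2-\gamma/3}\})$.
\end{lemma}
\begin{proof}
Let $H = \lceil 8/\eps \rceil$. The second bound follows from \cref{lem:maximal,lem:auction}.

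For the first bound, form a subgraph $G'$ by keeping, for each $u \in C_0$, any $2|C_0|+1$ of its edges, or all of them if it has fewer. Discard isolated vertices. Then $G'$ has $O(|C_0|^2)$ vertices and edges. Run \cref{lem:auction} on $G'$, computing the maximal matchings greedily. The resulting cover $C$ of $G'$ has $|C| \le 2|N| \le 2|C_0|$, so it contains every $u \in C_0$ for which we kept $2|C_0|+1$ edges. Every edge of $G$ that is missing from $G'$ has such an endpoint. Hence $C$ also covers $G$.
\end{proof}

\subsection{Worst-case update time}

\begin{proof}[Proof of \cref{thm:matching}]
To \emph{patch} a pair $(N,C)$ with an update, remove a deleted edge from $N$ if it is there, or append an endpoint of an inserted edge to $C$ if that edge is uncovered. This keeps $N$ a matching and $C$ a cover, and takes time $\Ot(1)$ using balanced search trees. The output pair is patched at every update, and is replaced from time to time as follows.

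\emph{Phases.} Let $z$ be the size of the output cover just before a phase begins. The phase consists of the next $w = \lfloor \eps z/100 \rfloor + 1$ updates. Its \emph{snapshot} is the graph just after the first of them. During the phase we do three things in the background.
\begin{enumerate}
\item Bring the adjacency lists and the data structure of \cref{lem:maximal} from the previous snapshot to the new one. Later updates wait in a buffer.
\item Apply \cref{lem:rebuild} to the snapshot, obtaining a pair $(N^*,C^*)$. As $C_0$ we use the output cover as patched by the first update of the phase. It has at most $z+1$ vertices and remains available, because patching only appends to it.
\item Patch a copy of $(N^*,C^*)$ with the other $w-1$ updates of the phase.
\end{enumerate}
The first two steps are spread evenly over the first $\lceil w/2 \rceil$ updates, as is the copying. The patching in the third step is done during the remaining updates, at a rate of two per update. At the last update of the phase, the patched pair becomes the output.

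\emph{Approximation.} We show by induction that the output always satisfies $|C| \le (1+\eps)|N|$. This holds for the initial empty pair. Consider a phase whose snapshot has maximum matching size $\mu_0$, and let $z'$ and $w'$ be the parameters of the next phase. For as long as the new pair is the output, it has been patched at most
\[ \Delta = (w-1) + (w'-1) \le \eps(z+z')/100 \]
times. By induction $z \le 2(\mu_0+1)$, and by construction $z' \le |C^*| + w - 1 \le \frac54\mu_0 + z/100$. If $\mu_0 = 0$, then $w = w' = 1$ and $\Delta = 0$. Otherwise $z, z' \le 4\mu_0 \le 4|C^*| \le 5|N^*|$. In both cases $\Delta \le \eps|N^*|/10$. So the output satisfies
\[ |C| \le (1 + \eps/4 + \eps/10)|N^*| \le (1+\eps)(1-\eps/10)|N^*| \le (1+\eps)|N|. \]

\emph{Running time.} Let $z^-$ and $w^-$ be the parameters of the previous phase. The maximum matching size was at least $z^-/2$ before that phase, and it changes by at most one per update. So $z \ge z^-/2 - w^- \ge 0.49z^- - 1$, which implies $w^- = O(w)$. The first step performs $w^-$ updates, and therefore costs $n^{o(1)}$ per update of the current phase. The patching costs $\Ot(1)$ per update. Finally, $w = \Omega(\eps(z+1))$, so the second step and the copying cost
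\[ \Ot\left(\eps^{-5}\min\left\{z+1, \ \frac{n^{2-\gamma/3}}{z+1}\right\}\right) \le \Ot\left(\eps^{-5} n^{1-\gamma/6}\right) \]
per update.
\end{proof}

\end{document}
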